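\documentclass{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[bookmarks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newcounter{NoMain}
\newtheorem{mainthm}[NoMain]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bw}{\mathbf{w}}

\begin{document}
\title{On property $(TTT)$ with Banach coefficients for higher rank groups and their lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ozawa and Dumas proved that higher rank simple algebraic groups over local fields, and their lattices, have property $(TTT)$: their wq-cocycles with values in Hilbert spaces are bounded. We prove that the same holds in every Banach space of nontrivial type, and that the linear part only needs to be uniformly bounded. This class of Banach spaces is optimal. The proof also shows that every continuous affine isometric action of these groups on a space of nontrivial type has a fixed point.
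\end{abstract}

\section{Introduction}

\begin{definition}\label{def:wq}
Let $G$ be a locally compact second countable group and $E$ a separable Banach space. A Borel map $b:G\to E$ which is bounded on compact sets is a \emph{wq-cocycle} if there is a map $\pi:G\to B(E)$ such that
\begin{itemize}
\item $g\mapsto\pi(g)\xi$ is Borel for every $\xi\in E$, and $\sup_{g}\Vert\pi(g)\Vert<+\infty$;
\item the \emph{defect} $D=\sup_{g,h\in G}\Vert b(gh)-b(g)-\pi(g)b(h)\Vert$ is finite.
\end{itemize}
The group $G$ has \emph{property $(TTT_E)$} if every wq-cocycle $G\to E$ is bounded.
\end{definition}

The map $\pi$ is not assumed to be multiplicative, and its values need not be invertible. Restricting to Hilbert spaces and unitary operators $\pi(g)$ gives Ozawa's property $(TTT)$ (\cite{Oza}), which strengthens Kazhdan's property $(T)$ and property $(TT)$ of Burger and Monod (\cite{BM}). The version with isometries of uniformly convex spaces was considered by Bj\"orklund and Hartnick (\cite{BH}), who asked for more examples in the case of $L^p$-spaces.\medskip

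By a \emph{higher rank group} we mean a finite product $\prod_i\bG_i(\K_i)$, where $\K_i$ is a local field and $\bG_i$ is a connected almost $\K_i$-simple algebraic group of $\K_i$-rank at least $2$. Ozawa proved $(TTT)$ for $SL_n(\K)$, $n\geq3$, and its lattices. Dumas extended this to all higher rank simple groups and their lattices (\cite{Dum}). Both proofs go through positive definite kernels, so they are tied to Hilbert spaces. There are Banach space results when $\pi$ is an isometric representation (see \cite{Mim,dLMdlS}). For general wq-cocycles we know of no earlier result, even for $SL_3(\R)$ and $E=L^p$ with $p>2$. Our main result is the following.

\begin{mainthm}\label{thm:main}
Let $G$ be a higher rank group and $\Gamma$ a lattice in $G$. Then $G$ and $\Gamma$ have property $(TTT_E)$ for every separable Banach space $E$ of nontrivial type.
\end{mainthm}

This covers all uniformly convex spaces, in particular commutative and noncommutative $L^p$-spaces for $1<p<\infty$, as well as some nonreflexive spaces. The assumption on the rank cannot be removed, since simple groups of rank one act properly on $L^p$ for large $p$ (\cite{CTV}). The assumption on $E$ is also optimal.

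\begin{mainthm}\label{thm:optimal}
Let $\Lambda$ be a higher rank group or a lattice in such a group, and let $E$ be a Banach space. Then $E$ has nontrivial type if and only if $\Lambda$ has $(TTT_F)$ for every separable Banach space $F$ finitely representable in $E$.
\end{mainthm}

The counterexample needed here is due, for countable groups, to Vergara and to Gartland, Vergara and Zheng (\cite{Ver,GVZ}). We only adapt it to the locally compact setting. Finally, when the defect is zero, our estimates produce a fixed point.

\begin{mainthm}\label{thm:fixed}
Every continuous affine isometric action of a higher rank group, or of a lattice in such a group, on a Banach space of nontrivial type has a fixed point.
\end{mainthm}

Over non-archimedean fields, this follows from the work of Lafforgue and Liao on strong property $(T)$ (\cite{Laf,Lia}). Over $\R$, the uniformly convex case was conjectured in \cite{BFGM} and proved by Oppenheim and by de Laat and de la Salle (\cite{Opp,dLdlS}). Yao recently proved strong property $(T)$ for $SL_3(\R)$ with respect to all spaces of nontrivial type (\cite{Yao}). To our knowledge, Theorem \ref{thm:fixed} is new for $Sp_4(\R)$ and its lattices. We do not prove strong property $(T)$ for these groups.\medskip

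As usual, the main cases are $SL_3$ and $Sp_4$. From \cite{Opp,dLdlS} we take the idea of averaging along a product of larger and larger measures on root subgroups, and of comparing two consecutive averages inside a nilpotent subgroup. For a wq-cocycle, each comparison would cost a multiple of the defect, and these errors are not summable. To avoid this, we use one fixed word in five or six consecutive root subgroups, in which the first and last measures never grow. All comparisons then take place in a chain of two or three nilpotent subgroups. A single bounded perturbation of $b$ removes the defect along the whole chain, so that the defect is paid only once. This perturbation extends the averaging over one abelian subgroup used by Ozawa in \cite{Oza}.

The estimate on nilpotent groups is proved in Section \ref{sec:nil}, for all local fields at once. Its scheme, which is to localize a frequency and then gain a constant factor at many successive scales, goes back to Lafforgue (\cite{Laf}) and is also used in \cite{Opp,dLdlS,Yao}. Here each gain comes directly from the type inequality.

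\section{Preliminaries}

\subsection{Type}
A Banach space $E$ has type $p\in(1,2]$ with constant $T$ if, for all $\xi_1,\dots,\xi_n\in E$,
$$\Big(\E\Big\Vert\sum_i\varepsilon_i\xi_i\Big\Vert^2\Big)^{1/2}\leq T\Big(\sum_i\Vert\xi_i\Vert^p\Big)^{1/p},$$
where the $\varepsilon_i$ are independent uniform signs. It has \emph{nontrivial type} if this holds for some $p>1$ and some $T$. By Fubini's theorem and Minkowski's inequality, $L^2(X;E)$ then has type $p$ with the same constant, for any measure space $X$. By a theorem of Pisier (\cite{Pis}), $E$ fails to have nontrivial type if and only if $\ell^1$ is finitely representable in $E$. We work with complex spaces. For real spaces, the positive results follow by complexification.

\subsection{Lengths}
Let $b$ be a wq-cocycle with defect $D$. Set $L=\max(1,\sup_g\Vert\pi(g)\Vert)$ and $\alpha(g)\xi=\pi(g)\xi+b(g)$. By induction on $l$,
\begin{equation}\label{eq:products}
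\Vert\alpha(h_1)\cdots\alpha(h_l)0-b(h_1\cdots h_l)\Vert\leq lL^lD\qquad(h_1,\dots,h_l\in G).
\end{equation}
The function $\ell(g)=\sup_{x\in G}\Vert b(xg)-b(x)\Vert$ satisfies
\begin{equation}\label{eq:length}
\Vert b(g)\Vert-\Vert b(1)\Vert\leq\ell(g)\leq L\Vert b(g)\Vert+D.
\end{equation}
It is a \emph{length}, meaning that it is symmetric, subadditive and bounded on compact sets. By \eqref{eq:length}, $b$ and $\ell$ are bounded on the same subsets of $G$.

\subsection{Measures on a local field}
All measures are finite complex Borel measures, and $\Vert\mu\Vert$ is the total variation norm. If $u$ is a group homomorphism, $u(\mu)$ is the image of $\mu$. If $f$ takes values in a Banach space, we write $f(\mu)=\int f\,d\mu$.

Let $\K$ be a local field with an absolute value $|\cdot|$, the usual one if $\K=\R$ or $\C$. We denote closed balls by $B(a,r)$. Fix a nontrivial unitary character $\chi$ of $\K$. For a measure on $\K^n$, put $\widehat\mu(\eta)=\int\chi(\sum_js_j\eta_j)\,d\mu(s)$.

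Fix $\lambda\in\K$ with $q=|\lambda|\geq2$. Fix also a measure $\phi$ on $\K$ with an even Schwartz--Bruhat density, such that $\widehat\phi(\eta)=1$ for $|\eta|\leq1$ and $\widehat\phi(\eta)=0$ for $|\eta|\geq2$. For $r\in\Z$, let $\phi_r$ be the image of $\phi$ under $s\mapsto\lambda^rs$. It has total mass $1$, and $\Vert\phi_r\Vert=\Vert\phi\Vert$. There is $C_0$ such that for all $u\in\K$ and $r\in\Z$,
\begin{align}
\Vert\delta_u*\phi_r-\phi_r\Vert&\leq C_0|u|q^{-r},\label{eq:folner}\\
\int\log^2(2+|s|)\,d|\phi_r|(s)&\leq C_0(1+|r|)^2.\label{eq:moment}
\end{align}
The Fourier transform of $\Delta_r=\phi_r-\phi_{r+1}$ is supported in $\{q^{-r-1}\leq|\eta|\leq2q^{-r}\}$. In particular, $\Delta_r$ has total mass $0$ and
\begin{equation}\label{eq:kill}
\Delta_r*\phi_{r+2}=0.
\end{equation}

\section{Representations of nilpotent groups}\label{sec:nil}

\begin{definition}
Let $H$ be a locally compact group and $m\in\{1,2\}$. A \emph{window} in $H$ is a tuple $(x,v_m,\dots,v_0)$ of continuous homomorphisms $\K\to H$ such that the images of the $v_j$ commute with each other and, for a fixed choice of signs,
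$$x(t)^{-1}v_0(s)x(t)=v_0(s)\prod_{j=1}^mv_j(\pm st^j)\qquad(s,t\in\K).$$
\end{definition}

Given a window, an index $1\leq d\leq m$ and integers $r,r_0,\dots,r_m$, we consider the measure
\begin{equation}\label{eq:nu}
\nu=x(\phi_r)*v_m(\psi_m)*\cdots*v_0(\psi_0),\quad\text{where }\psi_d=\Delta_{r_d}\text{ and }\psi_j=\phi_{r_j}\text{ for }j\neq d,
\end{equation}
and the set
\begin{equation}\label{eq:I}
I=\{\tau\in\R\mid\tau\leq r\text{ and }j\tau-r_j\leq d\tau-r_d\text{ for all }0\leq j\leq m\}.
\end{equation}

\begin{prop}\label{prop:window}
For every $p>1$ and $T$ there are $C,\kappa>0$ with the following property. Let $\rho$ be a strongly continuous isometric representation of $H$ on a space $E$ of type $p$ with constant $T$. If $I$ contains an interval of length $k$, then $\Vert\rho(\nu)\Vert\leq Ce^{-\kappa k}$.
\end{prop}

We start with a lemma about the group $\K$ alone. If $\rho$ is a strongly continuous isometric representation of $\K$ and $S\subset\K$, we say that a vector $\xi$ has \emph{spectrum in $S$} if $\rho(\mu)\xi=\xi$ for every measure $\mu$ such that $\widehat\mu=1$ on $S$. These vectors form a linear subspace.

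\begin{lem}\label{lem:half}
For every $p>1$ and $T$ there are $n\geq1$, $t_1,\dots,t_n\in B(0,1)$ and $\varepsilon\in(0,1]$ with the following property. Let $\rho$ be a strongly continuous isometric representation of $\K$ on a space of type $p$ with constant $T$, let $d\in\{1,2\}$ and $c\in\K^*$. If $\xi_i$ has spectrum in $B(ct_i^d,\varepsilon|c|)$ for $1\leq i\leq n$, then
$$\Big\Vert\frac1n\sum_{i=1}^n\xi_i\Big\Vert\leq\frac12\max_i\Vert\xi_i\Vert.$$
\end{lem}

\begin{proof}
Replacing $\rho(s)$ by $\rho(s/c)$ and rescaling the vectors, we may assume that $c=1$ and $\max_i\Vert\xi_i\Vert=1$. Choose $n$ with $2Tn^{1/p}\leq n/4$. Let $\Omega$ be the closure of $\chi(\K)$, a nontrivial compact subgroup of the circle. If $\omega$ is uniformly distributed in $\Omega^n$, its coordinates are independent and centered. By symmetrization,
\begin{equation}\label{eq:type}
\E\Big\Vert\sum_i\omega_i\xi_i\Big\Vert\leq2Tn^{1/p}\leq\frac n4.
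\end{equation}

Since $B(0,1)$ is uncountable, it contains an element $t$ which is transcendental over the prime field. Put $t_i=t^i$. The homomorphism $u\mapsto(\chi(ut_i^d))_i$ has dense image in $\Omega^n$. Indeed, if a character $\omega\mapsto\prod\omega_i^{k_i}$ is trivial on the image, then $\sum k_it^{di}=0$. Hence all the $k_i$ vanish in $\K$, and the character is trivial on $\Omega^n$. By compactness, there is $M$ such that for $d\in\{1,2\}$ and every $\omega\in\Omega^n$, some $u\in B(0,M)$ satisfies $|\chi(ut_i^d)-\omega_i|\leq1/8$ for all $i$.

Choose an integer $r\geq0$ with $C_0Mq^{-r}\leq1/8$, and let $\varepsilon=q^{-r}$. The measure $d\mu_i(s)=\overline{\chi(st_i^d)}\,d\phi_r(s)$ has Fourier transform $1$ on $B(t_i^d,\varepsilon)$, so $\rho(\mu_i)\xi_i=\xi_i$. For $|u|\leq M$, \eqref{eq:folner} gives
$$\Vert\delta_u*\mu_i-\chi(ut_i^d)\mu_i\Vert=\Vert\delta_u*\phi_r-\phi_r\Vert\leq1/8.$$
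Thus for every $\omega\in\Omega^n$ there is $u$ such that $\Vert\rho(u)\xi_i-\omega_i\xi_i\Vert\leq1/4$ for all $i$. Then
$$\Big\Vert\sum_i\xi_i\Big\Vert=\Big\Vert\sum_i\rho(u)\xi_i\Big\Vert\leq\Big\Vert\sum_i\omega_i\xi_i\Big\Vert+\frac n4.$$
We conclude by averaging over $\omega$ and using \eqref{eq:type}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:window}]
Since the $\psi_j$ are even, we may assume that all the signs in the window are $+$. Let $n,t_i,\varepsilon$ be given by Lemma \ref{lem:half}. Put $\delta=\varepsilon/14$ and fix an integer $h\geq1$ with $16q^{1-h}\leq\varepsilon/2$. Note that $\sum_{l\geq1}q^{-lh}\leq\delta$. As $\Vert\nu\Vert\leq2\Vert\phi\Vert^4$, we may assume that $k\geq3h$.\medskip

Apply a smooth (or locally constant) partition of unity to $\widehat{\Delta}_0$ and dilate. This writes $\Delta_{r_d}$ as a finite sum of measures $\theta$, each with $\widehat\theta$ supported in a ball $B(a,\delta|a|)$ with $|a|\geq q^{-r_d-1}$. The number of terms and their norms do not depend on $r_d$. It is therefore enough to treat one term.

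Let $f$ be the product measure on $\K^{m+1}$ whose factors are $\theta$ in position $d$ and $\phi_{r_j}$ in position $j\neq d$. Let $v(s_0,\dots,s_m)=\prod_jv_j(s_j)$. Fix $\xi\in E$ and put $\zeta_0=\rho(v(f))\xi$. We have to bound $\rho(x(\phi_r))\zeta_0$. The function $\widehat f$ is supported in
$$\Sigma=\{\eta\in\K^{m+1}\mid|\eta_d-a|\leq\delta|a|\text{ and }|\eta_j|\leq2q^{-r_j}\text{ for }j\neq d\}.$$

Write $P_\eta(t)=\sum_j\eta_jt^j$. For the representation $\rho\circ v_0$ of $\K$, we claim that
\begin{equation}\label{eq:spectrum}
\rho(x(t))\zeta_0\text{ has spectrum in }\{P_\eta(t)\mid\eta\in\Sigma\}.
\end{equation}
Indeed, let $\mu$ be a measure on $\K$ and $\mu^t$ its image under $s\mapsto(s,st,\dots,st^m)$. The window relation gives
$$\rho(v_0(\mu))\rho(x(t))\zeta_0=\rho(x(t))\rho(v(\mu^t*f))\xi,$$
and $\widehat{\mu^t}(\eta)=\widehat\mu(P_\eta(t))$. If this equals $1$ on $\Sigma$, then $\mu^t*f=f$. This proves the claim.\medskip

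Let $J$ be the middle third of an interval of length $k$ contained in $I$. For $j\neq d$, the affine function $\tau\mapsto(d\tau-r_d)-(j\tau-r_j)$ is nonnegative on $I$ and its slope has absolute value at least $1$. Hence, for $\tau\in J$,
\begin{equation}\label{eq:margin}
\tau\leq r-k/3\qquad\text{and}\qquad j\tau-r_j\leq d\tau-r_d-h\quad(j\neq d).
\end{equation}
Let $\tau\in J$ be an integer, $c=a\lambda^{d\tau}$, and $t=\lambda^\tau(t_i+w)$ with $|w|\leq\delta$. For $\eta\in\Sigma$ we have
$$\Big|\frac{\eta_dt^d}{c}-t_i^d\Big|\leq\Big|\frac{\eta_d}a-1\Big|\,|t_i+w|^d+|(t_i+w)^d-t_i^d|\leq7\delta.$$
By \eqref{eq:margin}, $|\eta_jt^j/c|\leq8q^{1-h}$ for $j\neq d$. Therefore
\begin{equation}\label{eq:ball}
P_\eta(t)\in B(ct_i^d,\varepsilon|c|)\qquad(\eta\in\Sigma).
\end{equation}

Put $N=\lfloor k/(3h)\rfloor$ and choose integers $\tau_1<\dots<\tau_N$ in $J$ with $\tau_{l+1}=\tau_l+h$. Define
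$$A_l=\frac1n\sum_{i=1}^n\delta_{\lambda^{\tau_l}t_i},\qquad\zeta_l=\rho(x(A_l))\zeta_{l-1}.$$
The vector $\rho(x(\lambda^{\tau_l}t_i))\zeta_{l-1}$ has the same norm as $\zeta_{l-1}$. It is a convex combination of vectors $\rho(x(t))\zeta_0$ with $t=\lambda^{\tau_l}(t_i+w)$ and $|w|\leq\delta$. By \eqref{eq:spectrum} and \eqref{eq:ball}, Lemma \ref{lem:half} applies with $c=a\lambda^{d\tau_l}$ and gives $\Vert\zeta_l\Vert\leq\frac12\Vert\zeta_{l-1}\Vert$. So $\Vert\zeta_N\Vert\leq2^{-N}\Vert\zeta_0\Vert$.

Finally, the probability measure $A=A_N*\cdots*A_1$ is supported in $B(0,2q^{r-k/3})$. By \eqref{eq:folner}, $\Vert\phi_r*A-\phi_r\Vert\leq2C_0q^{-k/3}$. Hence
$$\Vert\rho(x(\phi_r))\zeta_0\Vert\leq\big(2^{-N}\Vert\phi\Vert+2C_0q^{-k/3}\big)\Vert f\Vert\,\Vert\xi\Vert,$$
which is the desired bound.
\end{proof}

We will apply Proposition \ref{prop:window} to regular representations, through the following standard form of transference. Let $H$ be a nilpotent locally compact second countable group. It is unimodular and amenable, so it has a sequence of compact sets $F_N$ of positive Haar measure such that $|F_Nh\triangle F_N|/|F_N|\to0$ for every $h\in H$.

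\begin{lem}\label{lem:transfer}
Let $\rho$ be the right regular representation of $H$ on $L^2(H;E)$, with $E$ separable, and let $\nu$ be a measure on $H$. There is a sequence $\varepsilon_N\to0$ such that, for every bounded Borel map $Q:H\to E$,
$$\frac1{|F_N|}\int_{F_N}\Big\Vert\int_HQ(yh)\,d\nu(h)\Big\Vert\,dy\leq(\Vert\rho(\nu)\Vert+\varepsilon_N)\sup_H\Vert Q\Vert.$$
\end{lem}

\begin{proof}
For fixed $h$, the function $y\mapsto1_{F_N}(y)Q(yh)$ is at distance at most $|F_Nh^{-1}\triangle F_N|^{1/2}\sup\Vert Q\Vert$ from $\rho(h)(1_{F_N}Q)$ in $L^2(H;E)$. Integrating over $h$ and using the Cauchy--Schwarz inequality gives the result, with
$$\varepsilon_N=\int\big(|F_Nh^{-1}\triangle F_N|/|F_N|\big)^{1/2}\,d|\nu|(h).$$
This tends to $0$ by dominated convergence.
\end{proof}

\section{The groups \texorpdfstring{$SL_3(\K)$ and $Sp_4(\K)$}{SL3(K) and Sp4(K)}}\label{sec:rank2}

In this section, $G$ is $SL_3(\K)$ or $Sp_4(\K)$, the latter being defined by the matrix $\left(\begin{smallmatrix}0&I_2\\-I_2&0\end{smallmatrix}\right)$. Let $e_{ij}$ be the matrix units. We consider $n$ root subgroups $u_j(s)=1+sX_j$ and a vector $\bw\in\Z^n$.

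For $SL_3(\K)$, we take $n=5$, $\bw=(0,2,3,2,0)$ and
$$(X_1,\dots,X_5)=(e_{32},\ e_{12},\ e_{13},\ e_{23},\ e_{21}).$$
There are $R=3$ windows, $W_i=(u_i,u_{i+1},u_{i+2})$ for $i=1,2,3$, since
$$u_i(t)^{-1}u_{i+2}(s)u_i(t)=u_{i+2}(s)u_{i+1}(\pm st).$$

For $Sp_4(\K)$, we take $n=6$, $\bw=(0,4,5,7,3,0)$ and
$$(X_1,\dots,X_6)=(e_{12}-e_{43},\ e_{13},\ e_{14}+e_{23},\ e_{24},\ e_{21}-e_{34},\ e_{31}).$$
There are $R=2$ windows, $W_1=(u_1,u_2,u_3,u_4)$ and $W_2=(u_3,u_4,u_5,u_6)$. Indeed, in every characteristic,
\begin{align*}
u_1(t)^{-1}u_4(s)u_1(t)&=u_4(s)u_3(-st)u_2(st^2),\\
u_3(t)^{-1}u_6(s)u_3(t)&=u_6(s)u_5(-st)u_4(-st^2).
\end{align*}

In both cases, $u_1(\K)$ and $u_2(\K)$ commute. The closed subgroup $H_i$ generated by $W_i$ is nilpotent, because a permutation of the basis makes it upper unitriangular. For $\br=(r_1,\dots,r_n)\in\Z^n$ and $k\geq0$, put
$$\mu(\br)=u_1(\phi_{r_1})*\cdots*u_n(\phi_{r_n}),\qquad\mu_k=\mu(k\bw).$$

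Each $u_j$ with $1<j<n$ is an inner term $v_d$ of exactly one window. We attach to $j$ and $\br$ the measure $\nu_{j,\br}$ of \eqref{eq:nu} for this window and this $d$, where each $u_l$ in the window carries the exponent $r_l$. Thus $\mu(\br)-\mu(\br+e_j)$ is obtained from $\mu(\br)$ by replacing the factors in this window by $\nu_{j,\br}$. For $\br=\bw$, the sets $I$ of \eqref{eq:I} are the following.
$$\begin{array}{c|ccc|cccc}
&\multicolumn{3}{c|}{SL_3}&\multicolumn{4}{c}{Sp_4}\\\hline
j&2&3&4&2&3&4&5\\
\text{window}&W_1&W_2&W_3&W_1&W_1&W_2&W_2\\
d&1&1&1&2&1&2&1\\
I&[-1,0]&[1,2]&[2,3]&[-1,0]&[-2,-1]&[4,5]&[3,4]
\end{array}$$
For $\br=k\bw$ with $k\geq1$, these intervals are dilated by $k$. Changing each exponent by at most $7$ moves their endpoints by at most $14$. Let $E$ have nontrivial type, and let $\rho_i$ be the right regular representation of $H_i$ on $L^2(H_i;E)$. By Proposition \ref{prop:window}, and by the trivial bound when $k\leq28$, there are $C,\kappa>0$ such that
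\begin{equation}\label{eq:decay}
\Vert\rho_i(\nu_{j,\br})\Vert\leq Ce^{-\kappa k}\quad\text{if }\Vert\br-k\bw\Vert_\infty\leq7\text{ and }u_j\text{ is an inner term of }W_i.
\end{equation}

Now let $b:G\to E$ be a wq-cocycle, with $D,L,\alpha,\ell$ as before. For each $j$, a diagonal element of $G$ conjugates $u_j(s)$ to $u_j(\lambda^2s)$. Since $\ell$ is a length, it follows that
\begin{equation}\label{eq:log}
\ell(u_j(s))\leq C\log(2+|s|).
\end{equation}
Here and below, $C$ denotes constants which may depend on $b$. By \eqref{eq:moment} and \eqref{eq:log}, all the integrals below converge absolutely.

\begin{theorem}\label{thm:rank2}
There are $C,\kappa'>0$ such that for all $0\leq k\leq k'$,
\begin{equation}\label{eq:cauchy}
\Vert b(\mu_{k'})-b(\mu_k)\Vert\leq8L^4\Vert\phi\Vert^nD+Ce^{-\kappa'k}.
\end{equation}
Moreover, for every $s\in\K$,
\begin{equation}\label{eq:invariant}
\limsup_{k\to\infty}\Vert\alpha(u_2(s))b(\mu_k)-b(\mu_k)\Vert\leq\Vert\phi\Vert^nD.
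\end{equation}
In particular, $b$ is bounded on $u_2(\K)$.
\end{theorem}

We first define the perturbation of $b$. For $y=(y_1,\dots,y_R)\in H_1\times\dots\times H_R$ and $g_1,\dots,g_R\in G$, let
$$\Phi(y;g_1,\dots,g_R)=\alpha(y_1^{-1})\,\alpha(y_1g_1y_2^{-1})\,\alpha(y_2g_2y_3^{-1})\cdots\alpha(y_Rg_Ry_{R+1}^{-1})\,0,$$
where $y_{R+1}=1$. This is a Borel function of all its variables. Choose sets $F_N^i\subset H_i$ as in Lemma \ref{lem:transfer}, and let $\Phi_N(g_1,\dots,g_R)$ be the average of $\Phi(y;g_1,\dots,g_R)$ over $y\in F_N^1\times\dots\times F_N^R$. Put $D'=4L^4D$.

\begin{lem}\label{lem:slide}
We have $\Vert\Phi_N(g_1,\dots,g_R)-b(g_1\cdots g_R)\Vert\leq D'$. If $1\leq i<R$ and $h\in H_{i+1}$, then
$$\lim_{N\to\infty}\Vert\Phi_N(\dots,g_ih,g_{i+1},\dots)-\Phi_N(\dots,g_i,hg_{i+1},\dots)\Vert=0.$$
\end{lem}

\begin{proof}
By \eqref{eq:products}, $\Vert\Phi(y;g_1,\dots,g_R)-b(g_1\cdots g_R)\Vert\leq D'$ for every $y$, which gives the first claim. If $y'$ is obtained from $y$ by replacing $y_{i+1}$ by $y_{i+1}h^{-1}$, then
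$$\Phi(y;\dots,g_ih,g_{i+1},\dots)=\Phi(y';\dots,g_i,hg_{i+1},\dots).$$
So the norm in the second claim is at most $D'|F_N^{i+1}h^{-1}\triangle F_N^{i+1}|/|F_N^{i+1}|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank2}]
For $s\in\K^n$, we cut the word $u_1(s_1)\cdots u_n(s_n)$ into $R$ pieces in $R$ different ways, denoted by $\gamma_1(s),\dots,\gamma_R(s)\in G^R$. Omitting the variables, they are
\begin{align*}
SL_3:&\quad(u_1u_2u_3,\ u_4,\ u_5),\quad(u_1,\ u_2u_3u_4,\ u_5),\quad(u_1,\ u_2,\ u_3u_4u_5),\\
Sp_4:&\quad(u_1u_2u_3u_4,\ u_5u_6),\quad(u_1u_2,\ u_3u_4u_5u_6).
\end{align*}
The $i$-th piece of $\gamma_i$ is the whole window $W_i$. One passes from $\gamma_i$ to $\gamma_{i+1}$ by moving an element of $H_{i+1}$ from the end of the $i$-th piece to the beginning of the next one. Define
$$c_N^i(\br)=\int_{\K^n}\Phi_N(\gamma_i(s))\,d\phi_{r_1}(s_1)\cdots d\phi_{r_n}(s_n).$$
By Lemma \ref{lem:slide} and dominated convergence,
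\begin{equation}\label{eq:cuts}
\Vert c_N^i(\br)-b(\mu(\br))\Vert\leq\Vert\phi\Vert^nD'\qquad\text{and}\qquad\lim_{N\to\infty}\Vert c_N^i(\br)-c_N^1(\br)\Vert=0.
\end{equation}

Let $1<j<n$ and $\Vert\br-k\bw\Vert_\infty\leq7$. We claim that
\begin{equation}\label{eq:step}
\limsup_{N\to\infty}\Vert c_N^1(\br)-c_N^1(\br+e_j)\Vert\leq C(1+k)e^{-\kappa k},
\end{equation}
with $C$ independent of $k$. Let $W_i$ be the window having $u_j$ as an inner term, and put $\nu=\nu_{j,\br}$. By \eqref{eq:cuts}, we may replace $c_N^1$ by $c_N^i$. Let $S$ be the set of indices $l$ such that $u_l$ is not in $W_i$. Then
\begin{equation}\label{eq:difference}
c_N^i(\br)-c_N^i(\br+e_j)=\int\!\!\int_{H_i}\Phi_N(g_1,\dots,g_{i-1},h,g_{i+1},\dots,g_R)\,d\nu(h)\prod_{l\in S}d\phi_{r_l}(s_l),
\end{equation}
where the $g_{i'}$, $i'\neq i$, are the other pieces of $\gamma_i(s)$. They depend only on $(s_l)_{l\in S}$.

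Fix $(s_l)_{l\in S}$ and the $y_{i'}$ for $i'\neq i$. As a function of $y_i$ and $h$, the integrand factors as
$$\Phi(y;g_1,\dots,g_{i-1},h,g_{i+1},\dots,g_R)=\mathcal A(y_i)\,Q(y_ih).$$
Here $\mathcal A(y_i)$ is the composition of the first $i$ affine maps in the definition of $\Phi$. It does not depend on $h$, and its linear part has norm at most $L^3$. The map $Q:H_i\to E$ is given by
$$Q(z)=\alpha(zy_{i+1}^{-1})\,\alpha(y_{i+1}g_{i+1}y_{i+2}^{-1})\cdots\alpha(y_Rg_R)\,0,$$
which means $Q=b$ if $i=R$. With $g'=g_{i+1}\cdots g_R$, \eqref{eq:products} gives $\Vert Q(z)-b(zg')\Vert\leq D'$. Hence
\begin{equation}\label{eq:Q}
\Vert Q(zh)-Q(z)\Vert\leq2D'+\ell(h)+2\ell(g')\qquad(z,h\in H_i).
\end{equation}

The measure $\beta=u_j(\phi_{r_j+2})$ has total mass $1$. By \eqref{eq:kill} and the commutativity of the last terms of a window, $\nu*\beta=0$. So the function $Q_0(z)=Q(z)-\int Q(zh)\,d\beta(h)$ satisfies
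$$\int Q(zh)\,d\nu(h)=\int Q_0(zh)\,d\nu(h).$$
By \eqref{eq:Q}, \eqref{eq:log} and \eqref{eq:moment}, $Q_0$ is bounded, uniformly in the $y_{i'}$:
$$\sup_{H_i}\Vert Q_0\Vert\leq C\Big(1+k+\sum_{l\in S}\log(2+|s_l|)\Big).$$
Since $\nu$ has total mass $0$, the translation part of $\mathcal A(y_i)$ disappears when we integrate over $h$. Lemma \ref{lem:transfer} thus gives
$$\frac1{|F_N^i|}\int_{F_N^i}\Big\Vert\int\mathcal A(y_i)Q(y_ih)\,d\nu(h)\Big\Vert\,dy_i\leq L^3(\Vert\rho_i(\nu)\Vert+\varepsilon_N)\sup_{H_i}\Vert Q_0\Vert,$$
where $\varepsilon_N\to0$ does not depend on the variables we have fixed. Average over the $y_{i'}$ and integrate over the $s_l$. By \eqref{eq:moment}, the norm of \eqref{eq:difference} is at most $C(1+k)(\Vert\rho_i(\nu)\Vert+\varepsilon_N)$. Together with \eqref{eq:decay}, this proves \eqref{eq:step}.\medskip

Since $w_1=w_n=0$, one goes from $k\bw$ to $(k+1)\bw$ in at most $19$ steps of the kind considered in \eqref{eq:step}. Therefore
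$$\limsup_{N\to\infty}\Vert c_N^1(k'\bw)-c_N^1(k\bw)\Vert\leq C\sum_{l\geq k}(1+l)e^{-\kappa l}.$$
Using the first part of \eqref{eq:cuts} at the two endpoints only, we obtain \eqref{eq:cauchy}.\medskip

Fix $s\in\K$. As $u_1(\K)$ and $u_2(\K)$ commute, $\delta_{u_2(s)}*\mu_k-\mu_k$ is obtained from $\mu_k$ by replacing the factor $u_2(\phi_{kw_2})$ by $u_2(\delta_s*\phi_{kw_2}-\phi_{kw_2})$. By \eqref{eq:folner}, this measure has total variation $O(q^{-k})$. By \eqref{eq:moment} and \eqref{eq:log}, the integral of $\Vert b\Vert^2$ against its absolute value is $O(k^2)$. The Cauchy--Schwarz inequality gives $\Vert b(\delta_{u_2(s)}*\mu_k)-b(\mu_k)\Vert\to0$. On the other hand, $\mu_k$ has total mass $1$, so
$$\Vert\alpha(u_2(s))b(\mu_k)-b(\delta_{u_2(s)}*\mu_k)\Vert\leq\Vert\phi\Vert^nD.$$
This proves \eqref{eq:invariant}. It follows that
$$\Vert b(u_2(s))\Vert\leq(1+L)\sup_k\Vert b(\mu_k)\Vert+\Vert\phi\Vert^nD,$$
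and the supremum is finite by \eqref{eq:cauchy}.
\end{proof}

\section{Algebraic groups and their lattices}

Let $\bG$ be a connected almost $\K$-simple group of $\K$-rank at least $2$. By \cite[Ch.~I, Prop.~1.6.2]{Mar}, there is a central $\K$-isogeny $\iota$ from $SL_3$ or $Sp_4$ onto a closed subgroup of $\bG$. As in \cite{Dum}, we pass from this subgroup to $\bG(\K)$ with a theorem of Cornulier.

\begin{theorem}[{\cite[Thm.~1.4]{Cor}}]\label{thm:cornulier}
Every length on $\bG(\K)$ is either bounded or proper.
\end{theorem}

For lattices we need two more results. Write $|\cdot|_G$ and $|\cdot|_\Gamma$ for word lengths with respect to compact generating sets. If $\sigma:G/\Gamma\to G$ is a Borel section, let
$$c(x,g)=\sigma(x)^{-1}g\,\sigma(g^{-1}x)\in\Gamma,$$
so that $c(x,gh)=c(x,g)c(g^{-1}x,h)$. We equip $G/\Gamma$ with its invariant probability measure.

\begin{theorem}[\cite{LMR}, {\cite[\S2]{Sha}}, {\cite[\S5]{dlS}}]\label{thm:integrable}
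Let $\Gamma$ be a lattice in a higher rank group $G$. Then $\Gamma$ is finitely generated, $|\gamma|_\Gamma\leq C|\gamma|_G$ for some $C$ and all $\gamma\in\Gamma$, and there is a Borel section $\sigma$ with $\int_{G/\Gamma}|\sigma(x)|_G^2\,dx<+\infty$.
\end{theorem}

\begin{theorem}[{\cite[Cor.~9]{Oza}}]\label{thm:ozawa}
Let $\Gamma$ be a lattice in a locally compact second countable group $G$, and let $\ell:\Gamma\to\R_+$ be subadditive. If $g\mapsto\int_{G/\Gamma}\ell(c(x,g))\,dx$ is bounded, then $\ell$ is bounded.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $b:\bG(\K)\to E$ be a wq-cocycle and $\ell$ its length. By Theorem \ref{thm:rank2} applied to $b\circ\iota$, $\ell$ is bounded on $\iota(u_2(\K))$. This subgroup is not relatively compact, because $\iota$ is a finite morphism. So $\ell$ is bounded by Theorem \ref{thm:cornulier}. A length which is bounded on each factor of a finite product is bounded, hence every higher rank group $G$ has $(TTT_E)$.\medskip

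Let now $b:\Gamma\to E$ be a wq-cocycle with length $\ell$, and let $\sigma$ be as in Theorem \ref{thm:integrable}. The space $\widetilde E=L^2(G/\Gamma;E)$ is separable and has nontrivial type. For $g\in G$ and $F\in\widetilde E$, set
\begin{equation}\label{eq:induction}
\widetilde b(g)(x)=b(c(x,g)),\qquad(\widetilde\pi(g)F)(x)=\pi(c(x,g))F(g^{-1}x).
\end{equation}
Since $\ell$ is subadditive, \eqref{eq:length} and Theorem \ref{thm:integrable} give
$$\Vert\widetilde b(g)(x)\Vert\leq C\big(1+|\sigma(x)|_G+|g|_G+|\sigma(g^{-1}x)|_G\big).$$
So $\widetilde b$ takes values in $\widetilde E$ and is bounded on compact sets. Both maps in \eqref{eq:induction} are Borel by Fubini's theorem, and $\Vert\widetilde\pi(g)\Vert\leq L$. By the cocycle relation, $\widetilde b(gh)-\widetilde b(g)-\widetilde\pi(g)\widetilde b(h)$ is bounded pointwise by $D$. Thus $\widetilde b$ is a wq-cocycle on $G$, and it is bounded by the first part. By \eqref{eq:length},
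$$\int_{G/\Gamma}\ell(c(x,g))\,dx\leq L\Vert\widetilde b(g)\Vert+D,$$
and Theorem \ref{thm:ozawa} shows that $\ell$ is bounded.
\end{proof}

Recall that a Borel map $\varphi:\Lambda\to G'$ between locally compact groups is a quasi-homomorphism if it sends compact sets to relatively compact sets and $\{\varphi(gh)^{-1}\varphi(g)\varphi(h)\mid g,h\in\Lambda\}$ is relatively compact. If $b$ is a wq-cocycle on $G'$, then $b\circ\varphi$ is a wq-cocycle on $\Lambda$. As in \cite[Thm.~A]{Oza}, we deduce the following.

\begin{coro}
Let $\Lambda$ be a higher rank group or a lattice in such a group. If $G'$ has a proper wq-cocycle with values in a Banach space of nontrivial type, then every quasi-homomorphism $\Lambda\to G'$ has relatively compact image.
\end{coro}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Let $\alpha$ be a continuous affine isometric action of $\bG(\K)$ on $E$. Restricting to the closed affine span of an orbit, we may assume that $E$ is separable. Then $b(g)=\alpha(\iota(g))0$ is a wq-cocycle with defect $0$. By \eqref{eq:cauchy}, $b(\mu_k)$ converges to some $\xi\in E$. By \eqref{eq:invariant}, the continuous length $\ell_\xi(g)=\Vert\alpha(g)\xi-\xi\Vert$ vanishes on $\iota(u_2(\K))$.

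The rest is the classical Mautner argument. The group $u_2(\K)$ is the upper unipotent subgroup of a copy of $SL_2(\K)$, in which
$$\begin{pmatrix}1&(\lambda-1)/t\\0&1\end{pmatrix}\begin{pmatrix}1&0\\t&1\end{pmatrix}\begin{pmatrix}1&(\lambda^{-1}-1)/t\\0&1\end{pmatrix}=\begin{pmatrix}\lambda&0\\t&\lambda^{-1}\end{pmatrix}.$$
Letting $t\to0$, we see that $\ell_\xi(a)=0$, where $a$ is the image under $\iota$ of $\operatorname{diag}(\lambda,\lambda^{-1})$. So $\ell_\xi$ is invariant under conjugation by $a$, and it vanishes on the two subgroups contracted by $a$ and by $a^{-1}$. These are the unipotent radicals of two opposite proper parabolic subgroups. They generate the subgroup $\bG(\K)^+$, which is closed, normal and cocompact (\cite[Ch.~I, Prop.~1.5.4 and Thm.~2.3.1]{Mar}). The average of $\alpha(g)\xi$ over the compact group $\bG(\K)/\bG(\K)^+$ is a fixed point.

For a product, the fixed points of one factor form a closed affine subspace which is preserved by the other factors, and we argue by induction.

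For a lattice $\Gamma$, the formulas \eqref{eq:induction} define a Borel, hence continuous, affine isometric action of $G$ on $\widetilde E$ (see \cite[\S8]{BFGM}). Let $F$ be a fixed point. The function $\sigma(x)\gamma\mapsto\alpha(\gamma^{-1})F(x)$ on $G$ is invariant almost everywhere under each left translation. So it is essentially constant, and its value is fixed by $\Gamma$.
\end{proof}

\section{Banach spaces with trivial type}

The next proposition is the locally compact version of a result of \cite{Ver,GVZ}, and it uses their method of almost invariant kernels.

\begin{prop}\label{prop:L1}
Let $G$ be a higher rank group. There are a closed subspace $F$ of $L^1([0,1])$, a strongly continuous uniformly bounded representation $\pi$ of $G$ on $F$, and a continuous proper map $b:G\to F$ with $b(gh)=b(g)+\pi(g)b(h)$.
\end{prop}

\begin{proof}
Let $P\subset G$ be a product of minimal parabolic subgroups of the factors. It is closed, amenable and cocompact. Choose a Borel map $p:G\to P$ such that $p(x)^{-1}x$ stays in a compact set. By amenability, $L^2(P)$ contains almost invariant unit vectors which are real and compactly supported. Translating them by $p(x)$, we find inductively integers $1=R_1<R_2<\cdots$ and Borel maps $\xi_k$ from $G$ to the real unit vectors of $L^2(P)$ such that
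\begin{align*}
\Vert\xi_k(x)-\xi_k(y)\Vert^2&\leq2^{-k}&&\text{if }|x^{-1}y|_G\leq R_k,\\
\langle\xi_k(x),\xi_k(y)\rangle&=0&&\text{if }|x^{-1}y|_G>R_{k+1}.
\end{align*}
The map $\Xi(x)=(\xi_k(x)-\xi_k(1))_{k\geq1}$ takes values in $\mathcal H=\bigoplus_kL^2(P)$. Put $\psi(x,y)=\Vert\Xi(x)-\Xi(y)\Vert^2$ and $n(g)=\#\{k\mid R_{k+1}<|g|_G\}$. Then
\begin{equation}\label{eq:kernel}
0\leq\psi(x,y)-2n(x^{-1}y)\leq5.
\end{equation}

Let $F_0$ be the space of $f\in C_c(G)$ with integral zero, on which $G$ acts by left translations $\pi(g)$. For $f\in F_0$, set $N(f)=\Vert\int f(x)\Xi(x)\,dx\Vert$, so that
$$N(f)^2=-\frac12\iint f(x)\overline{f(y)}\psi(x,y)\,dx\,dy.$$
By \eqref{eq:kernel}, $N(\pi(g)f)^2\leq N(f)^2+\frac52\Vert f\Vert_1^2$. Thus $\Vert\pi(g)\Vert\leq3$ for the norm $\Vert f\Vert=\Vert f\Vert_1+N(f)$. The completion $F$ of $F_0$ is a subspace of $L^1(G)\oplus_1\mathcal H$, which embeds isometrically into $L^1([0,1])$. The representation is strongly continuous because $\Xi$ is bounded on compact sets.

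Finally, take $f_0\in C_c(G)$ nonnegative with integral $1$, and let $b(g)=\pi(g)f_0-f_0$. This is a continuous cocycle, and
$$N(b(g))^2=\iint f_0(x)f_0(y)\Big(\psi(gx,y)-\frac12\psi(x,y)-\frac12\psi(gx,gy)\Big)\,dx\,dy.$$
By \eqref{eq:kernel}, this tends to infinity when $g$ leaves every compact set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:optimal}]
If $E$ has nontrivial type, so does every space finitely representable in $E$, and Theorem \ref{thm:main} applies. Otherwise $\ell^1$ is finitely representable in $E$, hence so is the space $F\subset L^1([0,1])$ of Proposition \ref{prop:L1}. The cocycle $b$ is proper and $\Lambda$ is a closed noncompact subgroup of $G$. So $b$ is unbounded on $\Lambda$, and $\Lambda$ does not have $(TTT_F)$.
\end{proof}

For the equivalent norm $\sup_g\Vert\pi(g)f\Vert$ on $F$, the same cocycle defines an isometric action with unbounded orbits. Since $F$ has cotype $2$, nontrivial type cannot be replaced by finite cotype in Theorem \ref{thm:fixed}, nor in Theorem \ref{thm:main}, even for isometric $\pi$.

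\end{document}
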